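\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\unit}{\mathbf 1}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\VV}{\mathbf V}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\qdim}{qdim}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
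\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Geometric origin for quantum representations\\ of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Reshetikhin--Turaev representations of mapping class groups attached to a simple Lie algebra and a level are of geometric origin, in every genus. This was known in genus zero.

We replace the quantum group by its non-unimodular Borel subalgebra, whose double dual we trivialize up to an invertible object. The state spaces of the resulting non-semisimple theory are obtained from finite representations by repeatedly taking cohomology along the universal curve.

Modulo negligible morphisms, these spaces contain the Reshetikhin--Turaev representation tensored with a factor on which the Johnson kernel acts by scalars. Superrigidity removes this factor.
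\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A simple Lie algebra $\g$ and a level $k\geq1$ determine a modular fusion category $\CC(\g,k)$. The Reshetikhin--Turaev construction turns it into representations of mapping class groups \cite{Turaev,BK}, or equivalently into local systems on moduli spaces of curves. They are the quantum group counterpart of the conformal blocks of the Wess--Zumino--Witten model, see \cite{Finkelberg,BK} for the comparison.

A local system is \emph{of geometric origin} if it occurs in the cohomology of a family of smooth projective varieties. In genus zero, conformal blocks have this property. This comes from the hypergeometric solutions of the Knizhnik--Zamolodchikov equations \cite{SV}, through work of Ramadas, Looijenga, Belkale and Mukhopadhyay \cite{Ramadas,Looijenga,Belkale,BM}. See also \cite{BFS,BFM,GodfardSO3}.

The same is expected in higher genus, see \cite{Litt,GodfardHodge} for discussions. Some consequences of it have been proved by other means. Godfard showed that these local systems carry complex variations of Hodge structures \cite{GodfardHodge}, and Gilmer and Masbaum found invariant lattices for $SO(3)$ at prime level \cite{GM}. Geometric models in higher genus exist for \emph{non-semisimple} theories: Bezrukavnikov, Finkelberg and Schechtman glue factorizable sheaves over arbitrary curves \cite{BFS}, and De Renzi and Martel describe Lyubashenko's representations for the small quantum group of $\mathfrak{sl}_2$ by twisted homology of configuration spaces \cite{DM}. For the semisimple theories in higher genus the question has, to our knowledge, remained open, even for $\mathfrak{sl}_2$.

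Our starting point is an idea of Ha\"ioun, Stewart and Sytilidis \cite{HSS}. They argue that Reshetikhin--Turaev theory should be visible from the Borel subalgebra of the quantum group, provided that one does not use a pivotal structure on its modules. The double dual should be trivialized only up to an invertible object, whose square is the distinguished invertible object.

\subsection*{Results}
Fix a genus $g\geq1$. Let $\MM_n$ be the moduli space of curves of genus $g$ with $n+1$ marked points, a non-zero tangent vector at each, and a non-zero vector in the determinant of the Hodge bundle. The last vector accounts for the framing anomaly. One of the points is auxiliary and is colored by the unit, see Remark \ref{rmk:aux}. We call a local system \emph{geometric} if all its composition factors are of geometric origin.

\begin{theoremA}[See Theorem \ref{thm:main}]\label{thmA}
Let $\CC=\CC(\g,k)$, for any simple Lie algebra $\g$ and any level $k\geq1$. For all $g\geq1$, $n\geq0$ and objects $X_1,\dots,X_n$ of $\CC$, the Reshetikhin--Turaev local system $V_\CC(X_1,\dots,X_n)$ on $\MM_n$ is geometric.
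\end{theoremA}

These local systems are unitary, so they are direct sums of irreducible local systems of geometric origin. It follows that they can be written with matrices of algebraic integers, for every $\g$ and $k$ (Corollary \ref{cor:integral}).

The main ingredient is a non-semisimple version of the same statement.

\begin{theoremA}[See Theorem \ref{thm:borel}]\label{thmB}
Let $H$ be a finite-dimensional $\Z_{\geq0}$-graded Hopf algebra whose part of degree zero is the group algebra of an abelian group. Suppose that $H$-mod has a spherical twisted quasi-pivotal structure. Then, after twisting by one character, Lyubashenko's representations for the Drinfeld center of $H$-mod, with any graded colors, are geometric.
\end{theoremA}

\subsection*{A few words on where the argument comes from}
At the roots of unity relevant to $\CC(\g,k)$, the small quantum group is in general not a factorizable ribbon Hopf algebra. The double of the Borel algebra is factorizable, but a pivotal structure on the Borel algebra never makes it ribbon, because the Borel algebra is not unimodular. The twisted structure of \cite{HSS} does, and it can be chosen so that tilting modules keep their usual twist. We use this idea and not the string net construction of \cite{HSS}. Our structure fails their twist relation, so we describe state spaces in Lyubashenko's way.

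The Borel algebra is graded, and so are the state spaces. The action on the top degree is finite. To go down by one degree we add a marked point, color it by a Verma module and move it around the surface. This is an algebraic form of the screening operators of \cite{Felder,SV}, and is close to the Long--Moody construction \cite{Long}.

To return to the semisimple theory we discard negligible morphisms, as in \cite{BW}. What remains contains $V_\CC$ only up to an extra tensor factor. Such a factor was first noticed by Kerler, for $\mathfrak{sl}_2$ in genus one \cite{Kerler}. We never compute it. It is enough to know that separating twists act on it by scalars.

\subsection*{Future directions}
\paragraph{Other modular categories.} We say nothing about modular fusion categories which are unrelated to quantum groups.

\paragraph{Hodge numbers.} It would be interesting to read off the Hodge numbers of the Galois conjugates of $V_\CC$ from our construction.

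\subsection*{Outline}
Sections \ref{sec:geom} and \ref{sec:calculus} recall geometric local systems and state spaces of modular categories. In Section \ref{sec:twisted} we choose the twisted structure on the Borel algebra, and show that negligible tilting modules stay negligible over its double. Theorem \ref{thmB} is proved in Section \ref{sec:borel} and Theorem \ref{thmA} in Section \ref{sec:RT}. Section \ref{sec:examples} contains consequences and an example.

\section{Geometric local systems on moduli spaces of curves}\label{sec:geom}
Varieties are complex and quasi-projective, and local systems are complex of finite rank. We identify local systems with representations of the fundamental group.

\begin{definition}
An irreducible local system on a smooth connected variety $S$ is \emph{of geometric origin} if, on some dense open $U\subseteq S$, it is a direct summand of $R^if_*\C$ for a smooth projective morphism $f:Y\to U$. A local system is \emph{geometric} if all its composition factors are of geometric origin.
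\end{definition}

The following properties are standard.

\begin{lemma}\label{lem:stable}
\begin{enumerate}
\item Local systems with finite monodromy are geometric. Geometric local systems are closed under subquotients, extensions, duals, tensor products and pullback along dominant morphisms.
\item A local system is geometric if its pullback to a finite \'etale cover is.
\item A geometric local system of rank one has finite monodromy.
\item Let $p:S'\to S$ be a smooth morphism which is a topological fiber bundle with connected fibers. If $V$ is geometric, so are $R^0p_*V$ and $R^1p_*V$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two points follow from the K\"unneth formula, Poincar\'e duality and the semisimplicity of $R^if_*\C$ \cite[4.2.6]{Deligne}. The third is \cite[4.2.8]{Deligne}.

For the last, long exact sequences reduce us to the case where $V$ is irreducible. It is then a summand of $R^af_*\C$ for some $f:Y\to U'$ with $U'\subseteq S'$ dense open. Shrink $S$ so that $U'\to S$ and $Y\to S$ are fiber bundles. As $\pi_1(U'_s)\to\pi_1(S'_s)$ is onto, $H^i(S'_s;V)$ injects in $H^i(U'_s;V)$ for $i=0,1$. The Leray spectral sequence of $f$ degenerates, so the latter is a subquotient of $H^{a+i}(Y_s)$. After shrinking $S$ again, $Y\to S$ has a projective compactification by a relative normal crossings divisor. By the weight spectral sequence, every composition factor of $H^{a+i}(Y_s)$ occurs in the cohomology of a closed stratum, and these strata are smooth and projective over $S$.
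\end{proof}

\begin{notation}\label{not:groups}
Let $\Sigma$ be a compact oriented surface of genus $g\geq1$ with one boundary circle. The space $\MM_n$ is a smooth variety, and
\[
\Gamma_n:=\pi_1(\MM_n)=P_n\rtimes\Gamma_0 .
\]
Here $P_n$ is the pure braid group of $n$ framed points of $\Sigma$, based in a collar of $\partial\Sigma$. The group $\Gamma_0$ is a central extension of $\Mod(\Sigma)$ by $\Z$. It is a subgroup of the signature extension on which TQFTs act \cite{GMmaslov}.

Forgetting the first of the points in the collar gives a smooth fiber bundle $\MM_{n+1}\to\MM_n$ and an exact sequence
\begin{equation}\label{eq:birman}
1\to\Pi\to\Gamma_{n+1}\to\Gamma_n\to1 .
\end{equation}
The fiber is aspherical, and $\Pi$ is the fundamental group of the unit tangent bundle of $\Sigma$ minus $n$ points. The sequence has a section $\sigma$, which keeps the first point fixed next to $\partial\Sigma$.
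\end{notation}

\begin{remark}\label{rmk:aux}
The auxiliary point corresponds to $\partial\Sigma$, and makes $\MM_n$ a variety and not a stack. Nothing is lost by adding it. The local system $V_\CC$ is pulled back from the moduli stack without this point, and Lemma \ref{lem:stable}(4) for $R^0p_*$ descends Theorem \ref{thmA} to any variety which is finite \'etale over that stack.
\end{remark}

\section{Graphical calculus for modular categories in handlebodies}\label{sec:calculus}
Let $\mathcal A$ be a finite ribbon category over $\C$ with non-degenerate braiding, not necessarily semisimple. We write $c$ for its braiding, $\theta$ for its twist and $L=\int^YY^*\otimes Y$ for its coend. For an object $T$, we write $s_T$ for the natural endomorphism of the identity functor which encircles a strand by a loop colored by $T$.

\begin{definition}
For a tuple $X=(X_1,\dots,X_n)$ of objects of $\mathcal A$, we set
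\[
\VV(X)=X_1\otimes\dots\otimes X_n\otimes L^{\otimes g}.
\]
\end{definition}

We picture $\Sigma$ as the boundary of a handlebody with a disk removed. The handlebody is a slab carrying, from left to right, the $n$ marked points and $g$ arches. A strand colored by $Y$ running through an arch is recorded by the map $Y^*\otimes Y\to L$. In this way a ribbon graph in the handlebody, ending at the marked points, defines a morphism $\unit\to\VV(X)$. Ribbon graphs in $\Sigma\times[0,1]$ act by stacking.

\begin{theorem}[\cite{Lyubashenko,DGGPR,DGGPR2}]\label{thm:TQFT}
\begin{enumerate}
\item An $\mathcal A$-colored ribbon graph in $\Sigma\times[0,1]$ from $X$ to $X'$ defines a morphism $\VV(X)\to\VV(X')$. This is compatible with stacking, isotopy and the local relations of $\mathcal A$.
\item The group $\Gamma_0$ acts on the object $L^{\otimes g}$, the central $\Z$ acting by scalars. The operators are built from the ribbon structure and the integral of $L$. Conjugation by $\Id\otimes\varphi$, for $\varphi\in\Gamma_0$, takes the morphism of a graph to the morphism of its image under $\varphi$.
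\item Let $\gamma_h\subset\Sigma$ be the curve cutting off the last $h$ arches, $1\leq h\leq g$. A Dehn twist about $\gamma_h$ acts by a scalar multiple of $\Id\otimes\theta_{L^{\otimes h}}$. The curve $\gamma_h$ colored by $T$ acts by $\Id\otimes(s_T)_{L^{\otimes h}}$.
\end{enumerate}
\end{theorem}

In these references one caps off $\Sigma$ by a disk with a point colored by a projective object $P$, and the state space is $\Hom(P,\VV(X))$. The form above follows by naturality in $P$.

Framed braids are ribbon graphs, so $\Gamma_n$ acts on $\VV(X)$, naturally in each $X_j$. If $X_1=\unit$ the action is pulled back from $\Gamma_{n-1}$. In general $\sigma(\Gamma_{n-1})$ acts by $\Id_{X_1}$ tensored with its action on $\VV(X_2,\dots,X_n)$.

\subsection{Moving a point}\label{sec:moves}
Suppose that $\mathcal A=D$-mod for a ribbon Hopf algebra $D$, with $c(x\otimes y)=R_2y\otimes R_1x$. Then $L=D^*$, and $Y^*\otimes Y\to L$ takes $\xi\otimes y$ to $d\mapsto\xi(dy)$. The group $P_n$ is generated by framing twists and by loops composed of the following moves and their inverses, for a point colored by $X$.
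\begin{description}
\item[(a)] It passes the next marked point or arch. On one side this is $c$, and on the other it is the inverse braiding.
\item[(b)] It goes around the next marked point. This is the double braiding.
\item[(c)] It goes around the left foot of the next arch. This is the double braiding of $X$ with $D^*$, where $y\in D$ acts on $f\in D^*$ by $f\mapsto f(S(y)\,\cdot\,)$.
\item[(d)] It travels along the top of the next arch. This is the map
\[
X\otimes L\to L\otimes X=\Hom_\C(D,X),\qquad x\otimes f\mapsto\big[d\mapsto f(d_{(1)})\,S^{-1}(d_{(2)})x\big].
\]
\end{description}
In (d), a strand $Y$ in the arch is replaced by $Y\otimes{}^*X$, using the coevaluation $\unit\to{}^*X\otimes X$.

\subsection{The semisimple case}
For a modular fusion category $\CC$, the space $V_\CC(X):=\Hom_\CC(\unit,\VV(X))$ is the Reshetikhin--Turaev space of the closed surface. It is the skein module of the handlebody \cite{Turaev}.

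\begin{lemma}\label{lem:semisimple}
Every linear map $V_\CC(X)\to V_\CC(X')$ is a linear combination of ribbon graphs in $\Sigma\times[0,1]$. The character $\det V_\CC(X)$ of $\Gamma_n$ has finite order.
\end{lemma}
\begin{proof}
Maps of rank one are spanned by the cobordisms which are connected sums of two handlebodies containing graphs. Such a cobordism is obtained from the cylinder by surgery on a link. Up to a non-zero scalar, its operator is that of the link with the Kirby color. For the second claim, $\Gamma_n$ is generated by the central $\Z$ and by lifts of Dehn twists, and their eigenvalues are roots of unity \cite{BK}.
\end{proof}

\section{Twisted pivotal structures on Borel algebras}\label{sec:twisted}

\subsection{Graded Hopf algebras and their doubles}\label{sec:graded}
Let $H=H_0\oplus\dots\oplus H_t$ be a finite-dimensional graded Hopf algebra with $H_t\neq0$ and $H_0=\C G$, for a finite abelian group $G$. Let $\pi:H\to H_0$ be the projection and
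\[
A=\{h\in H: h_{(1)}\otimes\pi(h_{(2)})=h\otimes1\}.
\]
Then $H=A\rtimes\C G$, and $A$ is a connected graded braided Hopf algebra. Its integrals form the line $A_t$. Hence
\begin{equation}\label{eq:socle}
\{h\in H:H_{>0}\,h=0\}=H_t .
\end{equation}

Let $D=H^{*\mathrm{cop}}\bowtie H$ be the Drinfeld double. It is factorizable, with $R=\sum e_i\otimes e^i$ for dual bases of $H$ and $H^*$. We have $D=H^*H=HH^*$, and we grade $D$ by putting $H_j^*$ in degree $-j$. The characters of $G$ lie in $H^*$, and $\GG=G\times\widehat G$ is a group of grouplike elements of $D$.

The usual highest weight theory applies. In a simple graded $D$-module, the vectors killed by $H_{>0}$ form a line, which is the component of top degree. The group $\GG$ acts on this line by a character, and every character occurs.

Twisted quasi-pivotal structures on $H$-mod correspond to pairs in involution \cite{HSS}. We use the following form, which differs from that of \cite{HSS} by inverting both elements.

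\begin{definition}
A \emph{pair in involution} is a grouplike element $\kappa\in H$ and a character $\beta$ of $H$ such that
\[
S^2(h)=\beta^{-1}(h_{(1)})\,\kappa h_{(2)}\kappa^{-1}\,\beta(h_{(3)}).
\]
The pair, and the corresponding twisted quasi-pivotal structure, are \emph{spherical} if
\[
\Lambda h=\beta^2(h)\Lambda\qquad\text{and}\qquad h_{(1)}\lambda(h_{(2)})=\lambda(h)\kappa^2
\]
for a non-zero left integral $\Lambda\in H$ and a non-zero right integral $\lambda\in H^*$.
\end{definition}

By the theorem of Kauffman and Radford \cite{KR}, a spherical pair makes $D$ a ribbon Hopf algebra with pivotal element $\beta\kappa\in\GG$. Section \ref{sec:calculus} then applies to $D$-mod, the Drinfeld center of $H$-mod.

\subsection{The quantum Borel algebra}\label{sec:qborel}
Let $P$ be the weight lattice of $\g$ and $W$ its Weyl group. We write $(\alpha,\alpha)=2d_\alpha$, with $d_\alpha=1$ for short roots, and $d=\max d_\alpha$. The lattice $Q^\vee$ dual to $P$ is spanned by the coroots $\alpha/d_\alpha$. Let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and coroots. We set
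\[
\ell=d(k+h^\vee),\qquad v^a=\exp(-i\pi a/\ell)\quad\text{for }a\in\mathbb Q .
\]
Let $U$ be Lusztig's quantum group at $v$, with $\Delta(E_i)=E_i\otimes1+K_{\alpha_i}\otimes E_i$. Its finite-dimensional $P$-graded modules form a ribbon category. The Cartan part of the $R$-matrix is $v^{-(\mu,\nu)}$ and the pivotal element is $K_{-2\rho}$.

Choose a positive multiple $N$ of $2\ell$ with $N(P,P)\subseteq2\ell\Z$, and let $G=P/NP$, with elements $K_\gamma$. Let $A\subset U$ be the subalgebra generated by the $E_i$, and
\[
H=A\rtimes\C G,\qquad K_\gamma E_i=v^{(\gamma,\alpha_i)}E_iK_\gamma,\qquad\deg E_i=1 .
\]
We recall the following from \cite{Lusztig90,Lusztig}. The algebra $A$ is a finite-dimensional Nichols algebra, and its top component has weight
\[
\tau=\sum_{\alpha>0}(\ell/d_\alpha-1)\alpha=2\ell\rho^\vee-2\rho .
\]
The quasi-$R$-matrix of $U$ is the canonical element for the pairing of $A$ with the subalgebra generated by the $F_i$. Restriction therefore gives a braided monoidal functor
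\[
\Phi:U\text{-mod}\to D\text{-mod}.
\]
On a vector of weight $\mu$, the element $K_\gamma$ acts by $v^{(\gamma,\mu)}$ and $\chi\in\widehat G$ acts by $\chi(K_{-\mu})$.

\begin{proposition}\label{prop:pair}
Let $\kappa=K_{\ell\rho^\vee-\rho}$ and $\beta(K_\gamma)=v^{(\gamma,\,\ell\rho^\vee+\rho)}$. This is a spherical pair in involution, and $\Phi$ is a ribbon functor for the resulting ribbon structure.
\end{proposition}
\begin{proof}
We have $\ell\rho^\vee\in P$ because each $d_\alpha$ divides $\ell$. Write $d_i=d_{\alpha_i}$. The formula for $S^2$ is clear on $G$. On $E_i$, its right-hand side is multiplication by $v^{-\ell-d_i}v^{\ell-d_i}=v^{-2d_i}$, and so is $S^2$.

Let $a_t$ span $A_t$. We can take $\Lambda=(\sum_\gamma K_\gamma)a_t$, and for $\lambda$ the coefficient of $a_t$. Then $\Lambda K_\gamma=v^{-(\gamma,\tau)}\Lambda$ and $h_{(1)}\lambda(h_{(2)})=\lambda(h)K_\tau$. Clearly $\kappa^2=K_\tau$. We have $\beta^2(K_\gamma)=v^{-(\gamma,\tau)}$ because $(\gamma,4\ell\rho^\vee)\in2\ell\Z$.

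Finally $\beta\kappa$ acts on a vector of weight $\mu$ by $v^{-(\mu,\ell\rho^\vee+\rho)+(\mu,\ell\rho^\vee-\rho)}=v^{-2(\mu,\rho)}$, as $K_{-2\rho}$ does.
\end{proof}

We say that a $D$-module is \emph{of type $P$} if it is spanned by vectors on which $\GG$ acts as it does on a vector of some weight $\mu\in P$. Such a module $Y$ has a character $\ch Y\in\Z[P/NP]$. The modules $\Phi(T)$ and $L$ are of type $P$, and so are their tensor products and subquotients.

\begin{notation}
For $\nu\in P$, let $t_\nu\in\Hom(P,\C^\times)$ be $\mu\mapsto v^{-2(\mu,\nu+\rho)}$, and let $\theta_\nu=v^{-(\nu,\nu+2\rho)}$. We have $t_\nu=t_{\nu'}$ if and only if $\nu-\nu'\in\ell Q^\vee$. We call $\nu$ \emph{singular} if $t_\nu(\alpha)=1$ for some root $\alpha$. The weight $0$ is not singular, as $0<(\rho,\alpha)<\ell$ for $\alpha>0$.
\end{notation}

Only the Cartan part of $R$ contributes to the action of $\theta$ and $s_Y$ on a highest weight vector. So if $Y$ is of type $P$, then on a module generated by a highest weight vector of weight $\nu$ we have
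\begin{equation}\label{eq:scalars}
\theta=\theta_\nu,\qquad s_Y=\ch Y(t_\nu).
\end{equation}
In particular $\qdim Y=\ch Y(t_0)$.

\begin{lemma}\label{lem:orbit}
For $Y$ of type $P$, the numbers $\theta_\nu$ and $\ch Y(t_\nu)$ depend only on the orbit $Wt_\nu$.
\end{lemma}
\begin{proof}
We have $\theta_\nu=v^{(\rho,\rho)-(\nu+\rho,\nu+\rho)}$, which is unchanged when $W$ acts on $\nu+\rho$. If $\xi\in\ell Q^\vee$ then $2(\nu+\rho,\xi)\in2\ell\Z$. Also $(\xi,\xi)\in2\ell\Z$, because $d$ divides $\ell$ and $d(\eta,\eta)$ is even for $\eta\in Q^\vee$. So $\theta_{\nu+\xi}=\theta_\nu$.

For $\ch Y$ it suffices to treat a simple reflection $s_i$. Let $0\leq m<\ell/d_i$ be congruent to $(\nu+\rho,\alpha_i)/d_i$ modulo $\ell/d_i$. Then $s_it_\nu=t_{\nu-m\alpha_i}$. In the Verma module of $D$ with highest weight vector $x$ of weight $\nu$, the vector $F_i^mx$ is non-zero and killed by all $E_j$. Comparing the action of $s_Y$ on $x$ and on $F_i^mx$ gives $\ch Y(t_\nu)=\ch Y(t_{\nu-m\alpha_i})$.
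\end{proof}

\subsection{Negligible tilting modules}
An object of a ribbon category is \emph{negligible} if all its endomorphisms have quantum trace zero. Negligible objects are closed under direct sums, direct summands and tensoring with any object.

Let $T(\lambda)$ be the indecomposable tilting module of $U$ with highest weight $\lambda$. We use the following facts \cite{Andersen,AP,Sawin}, see also \cite[\S3.3]{BK}.
\begin{description}
\item[(T1)] Tilting modules form a ribbon category, and their characters span $\Z[P]^W$.
\item[(T2)] If $\lambda$ is not in the alcove of level $k$, then $T(\lambda)$ is a direct summand of $T(\lambda')\otimes T'$ for a singular $\lambda'$ and a tilting module $T'$. This is translation from a wall. Such modules $T(\lambda)$ and their direct sums are the negligible tilting modules.
\item[(T3)] The quotient of the tilting category by the morphisms which factor through a negligible tilting module is the modular fusion category $\CC=\CC(\g,k)$.
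\end{description}
The module $\Phi(T)$ can have more endomorphisms than $T$, so the next statement needs a proof.

\begin{proposition}\label{prop:negligible}
If $T$ is a negligible tilting module, then $\Phi(T)$ is negligible.
\end{proposition}
\begin{proof}
Let $Y$ be a Weyl module or an indecomposable tilting module, of highest weight $\lambda$. For any tilting module $T'$, the endomorphism $s_{T'}$ of $Y$ has the single eigenvalue $\ch T'(t_\lambda)$. By \eqref{eq:scalars} and (T1), we get
\begin{equation}\label{eq:linkage}
t_\nu\in Wt_\lambda\quad\text{for the highest weight $\nu$ of every composition factor of }\Phi(Y).
\end{equation}

We claim that a simple module $X$ of type $P$ with singular highest weight $\nu$ has $\qdim X=0$. Let $Y$ be the Weyl module of highest weight $N\rho$, so that
\[
\ch Y=e^{N\rho}\prod_{\alpha>0}\big(1+e^{-\alpha}+\dots+e^{-N\alpha}\big).
\]
The values of $t_\nu$ are $N$-th roots of unity. So $\ch Y(t_\nu)=(N+1)^r$, where $r\geq1$ is the number of positive roots with $t_\nu(\alpha)=1$. Likewise $\qdim Y=1$.

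We evaluate the Hopf link colored by $X$ and $\Phi(Y)$ in two ways. As the quantum trace of $s_{\Phi(Y)}$ on $X$, it is $(N+1)^r\qdim X$. On the other hand $t_{N\rho}=t_0$. By \eqref{eq:linkage} and Lemma \ref{lem:orbit}, $s_X$ acts on every composition factor of $\Phi(Y)$ by $\ch X(t_0)=\qdim X$. So its quantum trace is $\qdim X$. The claim follows.

If $\lambda'$ is singular, then by \eqref{eq:linkage} all composition factors of $\Phi(T(\lambda'))$ have quantum dimension zero. The quantum trace of an endomorphism can be computed on the layers of the socle filtration, so this module is negligible. We conclude by (T2).
\end{proof}

\section{Borel state spaces as geometric local systems}\label{sec:borel}
In this section $H$ is any Hopf algebra as in Section \ref{sec:graded}, equipped with a spherical pair in involution, and all modules are graded. The coend $L=D^*$ lives in degrees from $-t$ to $t$. The $R$-matrix, the ribbon element and the integral of $D$ have degree zero, so $\Gamma_n$ preserves the grading of $\VV(X)$. If all $X_j$ are simple, the \emph{depth} of a homogeneous component of $\VV(X)$ is the top degree of $\VV(X)$ minus its degree.

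\subsection{The top degree}
\begin{proposition}\label{prop:top}
One can twist the action of $\Gamma_0$ on $L^{\otimes g}$ by a character so that, for every tuple $X$ of simple modules, $\Gamma_n$ acts with finite image on the component of depth zero of $\VV(X)$.
\end{proposition}
\begin{proof}
Let $a_t$ span $A_t$, and let $\phi\in H_t^*$ take the value $1$ on $\gamma a_t$ for all $\gamma\in G$. The elements $y\phi$, for $y\in\GG$, form a basis of $D_{-t}$. In $D$ we have $\Delta(\phi)=\phi\otimes1$, up to terms whose first factor has degree greater than $-t$. We use this basis to identify $L_t=(D_{-t})^*$ with the functions on $\GG$. Conjugation by an element of $\GG$ is a scalar on $D_{-t}$.

The component of depth zero is the tensor product of the top lines of the $X_j$ with $L_t^{\otimes g}$. For degree reasons, only the Cartan part of $R$ contributes there. Consider the moves of Section \ref{sec:moves}, for a point on whose top line $\GG$ acts by $\xi$.
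\begin{itemize}
\item Framing twists and the moves (a) and (b) act by $|G|$-th roots of unity.
\item The move (c) translates functions on $\GG$ by an element $y_\xi$, and $\xi\mapsto y_\xi$ is a bijection $\widehat\GG\to\GG$.
\item The move (d) multiplies functions on $\GG$ by $\xi^{-1}$.
\end{itemize}
So $P_n$ acts by monomial matrices whose non-zero entries are $|G|$-th roots of unity. In particular it has finite image.

Take $n=1$, and let $F\subset GL(L_t^{\otimes g})$ be generated by the images of $P_1$ for all simple colors. This group is finite. It acts irreducibly, since up to scalars it contains all translations and all multiplications by characters of $\GG^g$. By Theorem \ref{thm:TQFT}(2), $\Gamma_0$ normalizes $F$. By Schur's lemma, its image in $\PGL(L_t^{\otimes g})$ embeds in $\operatorname{Aut}(F)$ and is finite.

As $\Gamma_0$ is finitely generated, we can twist by a character so that the determinant on $L_t^{\otimes g}$ has finite order. Then $\Gamma_0$ has finite image on $L_t^{\otimes g}$, and $\Gamma_n=P_n\rtimes\Gamma_0$ has finite image in depth zero.
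\end{proof}

We fix such a twist from now on. Theorem \ref{thm:TQFT} is not affected by it.

\subsection{The screening cocycle}
Let $M$ be the Verma module of trivial weight. It is induced from the trivial module of the subalgebra of $D$ generated by $H$ and $\widehat G$, and we write $m_0$ for its generator, of degree $0$. We have $M=H^*m_0$, and the formula $\langle\phi m_0,a\rangle=\phi(a)$ identifies $M^*$ with $A$. There is an exact sequence
\begin{equation}\label{eq:verma}
0\to M'\to M\to\unit\to0 ,
\end{equation}
where $M'$ lives in negative degrees.

\begin{lemma}\label{lem:screening}
Let $X$ be a tuple of simple modules and $y\in\VV(X)$. If $m_0\otimes y\in\VV(M,X)$ is fixed by $\Pi$, then $y$ has depth zero.
\end{lemma}
\begin{proof}
The vector $m_0$ is $H$-invariant. So for any module $Y$ and $z\in Y$ we have
\begin{equation}\label{eq:cc}
c(m_0\otimes z)=z\otimes m_0,\qquad c^2(m_0\otimes z)=\sum_ie^im_0\otimes e_iz .
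\end{equation}
By the first formula, the new point can be brought next to any marked point or arch without changing $y$. Each of the conditions below therefore concerns a single tensor factor of $\VV(X)$. It is enough to show that they force this factor to lie in its top degree.

Pair the second formula with $a\in A=M^*$. We find that if $c^2$ fixes $m_0\otimes z$, then $az=\varepsilon(a)z$ for all $a\in A$. Since $HA_{>0}=H_{>0}$, this gives $H_{>0}z=0$. For the move (b) around $X_j$, it says that $z$ lies in the top line of $X_j$.

Now let $f\in L$ satisfy the conditions given by an arch. The move (c) shows in the same way that $f$ vanishes on $S(H_{>0})D=H_{>0}H^*$. So $f$ is determined by the elements $h_\gamma\in H$, for $\gamma\in G$, defined by
\[
\phi(h_\gamma)=f(\gamma\phi)\qquad\text{for all }\phi\in H^*.
\]
The moves (d) and (a) are two paths from the left of the arch to its right. They differ by a loop, so they agree on $m_0\otimes f$:
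\[
f(d_{(1)})\,S^{-1}(d_{(2)})m_0=f(d)\,m_0\qquad\text{for all }d\in D.
\]
Take $d=\gamma\phi$. In $D$ the coproduct of $\phi$ is the opposite of its coproduct in $H^*$, and $S^{-1}(\phi)=\phi\circ S$. Pairing with $a\in A$ gives
\[
\phi\big(S(a)h_\gamma\big)=\varepsilon(a)\,\phi(h_\gamma)\qquad\text{for all }\phi\in H^*.
\]
So $h_\gamma$ is killed by $HS(A_{>0})=H_{>0}$, and $h_\gamma\in H_t$ by \eqref{eq:socle}. Thus $f$ is supported on $D_{-t}$, that is, $f\in L_t$.
\end{proof}

\subsection{Induction on the depth}
\begin{theorem}\label{thm:borel}
For every tuple $X$ of graded $D$-modules, $\VV(X)$ is a geometric local system on $\MM_n$.
\end{theorem}
\begin{proof}
By naturality in the colors we may assume that all $X_j$ are simple. We prove by induction on $e$ that the component of depth $e$ is geometric, for all $n$ and all $X$ at once. For $e=0$ this is Proposition \ref{prop:top}.

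Let $e\geq1$, and let $V=\VV(X)_m$ be the component of depth $e$, where $m$ is its degree. From \eqref{eq:verma} we get an exact sequence of representations of $\Gamma_{n+1}$
\[
0\to V'\to\VV(M,X)_m\to V\to0,\qquad V'=\VV(M',X)_m ,
\]
and $\Pi$ acts trivially on $V$. We make two observations about $V'$.

First, $V'$ is filtered by the spaces $\VV(Y,X)_m$, where $Y$ runs over the composition factors of $M'$. The top degree of $Y$ is negative, so each of these is zero or has depth less than $e$. Hence $V'$ is geometric on $\MM_{n+1}$. By Lemma \ref{lem:stable}(4), $H^1(\Pi,V')$ is geometric on $\MM_n$.

Second, as a representation of $\sigma(\Gamma_n)$ we have
\[
V'=\bigoplus_{j\geq1}M'_{-j}\otimes\VV(X)_{m+j},
\]
with trivial action on $M'_{-j}$. This is geometric on $\MM_n$, again by induction.

The group $\Gamma_n$ acts through $\sigma$ on the space of cocycles $Z^1(\Pi,V')$. The equivariant exact sequence
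\[
V'\to Z^1(\Pi,V')\to H^1(\Pi,V')\to0
\]
shows that $Z^1(\Pi,V')$ is geometric. Consider the map
\[
\delta:V\to Z^1(\Pi,V'),\qquad\delta(y)(\gamma)=\gamma\cdot(m_0\otimes y)-m_0\otimes y .
\]
It is equivariant, because $\sigma(\varphi)(m_0\otimes y)=m_0\otimes\varphi y$ for $\varphi\in\Gamma_n$. It is injective by Lemma \ref{lem:screening}, since $e\geq1$. So $V$ is geometric.
\end{proof}

\section{Reshetikhin--Turaev spaces as geometric local systems}\label{sec:RT}
We return to the quantum Borel algebra of Section \ref{sec:qborel}, and to $\CC=\CC(\g,k)$. The objects of $\CC$ are tilting modules, and in this section $X$ is a tuple of those. The notation $\VV$ refers to $D$-mod.

\subsection{Discarding negligible morphisms}
\begin{definition}
Let $\KK(X)$ be the quotient of $\Hom_D(\unit,\VV(\Phi X))$ by the subspace of those $f$ such that $f'\circ f=0$ for every morphism $f':\VV(\Phi X)\to\unit$.
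\end{definition}

The modules $\Phi X_j$ can be graded using their weights, and $\KK(X)$ is a subquotient of the representation $\VV(\Phi X)$ of $\Gamma_n$. So $\KK(X)$ is geometric by Theorem \ref{thm:borel}.

\begin{lemma}
Ribbon graphs colored by $\CC$ in $\Sigma\times[0,1]$ act on the spaces $\KK(X)$. Those in the handlebody define a family of maps $V_\CC(X)\to\KK(X)$, which commutes with this action and is not zero.
\end{lemma}
\begin{proof}
Graphs colored by tilting modules act through $\Phi$. By (T3), we must see that a graph with an edge colored by a negligible tilting module $T$ gives zero. Cut the graph along a level which crosses this edge, and move the intersection points to the collar. The morphism of the graph then factors through an object having $\Phi(T)$ as a tensor factor. This object is negligible by Proposition \ref{prop:negligible}. Any composite from $\unit$ to $\unit$ through it is a quantum trace, so it vanishes.

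The same argument applies in the handlebody, whose skein module is $V_\CC(X)$. The empty graph gives the unit $\unit\to L^{\otimes g}$. The counit is a left inverse for it, so it is non-zero in $\KK(\emptyset)$.
\end{proof}

\begin{definition}
Let $\Theta$ be the space of families of linear maps $u_X:V_\CC(X)\to\KK(X)$ which commute with all $\CC$-colored graphs in $\Sigma\times[0,1]$. By Theorem \ref{thm:TQFT}(2), applied to both categories, $\Gamma_0$ acts on $\Theta$ by $\varphi\cdot u=\varphi\circ u\circ\varphi^{-1}$. We let $\Gamma_n$ act through $\Gamma_0$.
\end{definition}

\begin{proposition}\label{prop:factor}
The space $\Theta$ is non-zero and finite-dimensional. For every $X$, evaluation is an injective map of representations of $\Gamma_n$
\[
V_\CC(X)\otimes\Theta\to\KK(X).
\]
In particular $V_\CC(X)\otimes\Theta$ is geometric.
\end{proposition}
\begin{proof}
We have just seen that $\Theta\neq0$. Evaluation is equivariant for $\Gamma_0$ by definition, and for $P_n$ because braids are graphs.

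Suppose that $\sum_ju_j(x_j)=0$, where $(x_j)$ is a basis of $V_\CC(X)$ and $u_j\in\Theta$. Fix $i$, a tuple $X'$ and $x'\in V_\CC(X')$. By Lemma \ref{lem:semisimple}, some combination of graphs takes $x_i$ to $x'$ and kills the other $x_j$. Applying it gives $u_i(x')=0$. So $u_i=0$, and evaluation is injective. As $V_\CC(\emptyset)\neq0$, the space $\Theta$ is finite-dimensional.
\end{proof}

\subsection{Separating twists}
\begin{proposition}\label{prop:separating}
Dehn twists about separating curves of $\Sigma$ act on $\Theta$ by scalars.
\end{proposition}
\begin{proof}
Every essential separating curve is the image of some $\gamma_h$ under a mapping class, so it suffices to treat $\gamma_h$.

There are finitely many orbits $Wt_\nu$, and $W$-invariant functions separate them. By Lemma \ref{lem:orbit} and (T1), there is a finite complex linear combination $\omega$ of tilting modules such that
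\[
\ch\omega(t_\nu)=\theta_\nu\qquad\text{for all }\nu\in P .
\]
Let $[\gamma_h,\omega]$ be the curve $\gamma_h$ colored by $\omega$. In $\CC$ we have $s_\omega=\theta$, since they agree on simple objects. By Theorem \ref{thm:TQFT}(3), the Dehn twist acts on every $V_\CC(X)$ as $[\gamma_h,\omega]$, up to a non-zero scalar independent of $X$.

In $D$-mod, consider $\eta=\theta-s_{\Phi\omega}$ on $L^{\otimes h}$. By \eqref{eq:scalars} it vanishes on every composition factor, so it is nilpotent. By naturality it commutes with every endomorphism $b$ of $L^{\otimes h}$. So $\eta b$ is nilpotent and has quantum trace zero. For $f:\unit\to\VV(\Phi X)$ and $f':\VV(\Phi X)\to\unit$, the number $f'\circ(\Id\otimes\eta)\circ f$ is such a trace, with $b$ a partial trace of $f\circ f'$. Hence $\Id\otimes\eta$ acts by zero on $\KK(X)$.

So the Dehn twist also acts on every $\KK(X)$ as $[\gamma_h,\omega]$, up to a non-zero scalar independent of $X$. Elements of $\Theta$ commute with $[\gamma_h,\omega]$, and the claim follows.
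\end{proof}

\subsection{Superrigidity and the main result}
We use two classical theorems, both for $g\geq2$. The first says that the Torelli group of $\Sigma$, modulo the subgroup generated by separating twists, is $\Lambda^3H_1(\Sigma;\Z)$ \cite{Johnson,Putman}. The second says that a finite-dimensional representation of a finite index subgroup of $\Sp_{2g}(\Z)$ agrees, on a smaller finite index subgroup, with an algebraic representation of $\Sp_{2g}(\C)$ \cite[\S16]{BMS}.

\begin{proposition}\label{prop:theta}
The representation $\Theta$ is geometric on $\MM_0$.
\end{proposition}
\begin{proof}
Write $V_0=V_\CC(\emptyset)$, which is not zero. For $g=1$, it has finite projective image \cite{NS}, hence finite image by Lemma \ref{lem:semisimple}. Then $\Theta$ is a summand of $V_0^*\otimes(V_0\otimes\Theta)$, which is geometric by Proposition \ref{prop:factor}.

Let $g\geq2$, and let $\Theta'$ be a composition factor of $\Theta$. By Proposition \ref{prop:separating}, the homomorphism $r:\Mod(\Sigma)\to\PGL(\Theta')$ kills all separating twists. So the Torelli group acts on $\End(\Theta')$ through $\Lambda^3H_1(\Sigma;\Z)$.

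The representation $\End(\Theta')$ is semisimple, being a tensor product of irreducible ones in characteristic zero. By Clifford's theorem, its restriction to the Torelli group is a direct sum of characters. These are permuted by $\Sp_{2g}(\Z)$, so each is fixed by a subgroup of finite index. Such a subgroup is Zariski dense, and has no coinvariants in $\Lambda^3H_1(\Sigma;\mathbb Q)$. So the characters have finite order, and the Torelli group has finite image under $r$.

The image of $r$ is a finitely generated linear group, hence residually finite. It therefore has a finite index subgroup which meets the image of the Torelli group trivially. On the preimage of this subgroup, $r$ factors through a finite index subgroup of $\Sp_{2g}(\Z)$. On a smaller one, it comes from an algebraic homomorphism $\Sp_{2g}(\C)\to\PGL(\Theta')$. This lifts to a linear representation $B$, because $\Sp_{2g}(\C)$ is simply connected. So on a finite \'etale cover of $\MM_0$ we have
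\[
\Theta'\simeq B\otimes\psi
\]
for some character $\psi$.

The local system $B$ is geometric, since its irreducible summands occur in tensor powers of $H^1$ of the universal curve. By Proposition \ref{prop:factor}, $V_0\otimes\Theta'\otimes B^*$ is geometric, and so is its summand $V_0\otimes\psi$. By Lemma \ref{lem:stable}(3), the determinant $\det V_0\cdot\psi^{\dim V_0}$ has finite order. So does $\det V_0$ by Lemma \ref{lem:semisimple}, and hence so does $\psi$. Thus $\Theta'$ is geometric on the cover, and we conclude by Lemma \ref{lem:stable}(2).
\end{proof}

\begin{theorem}\label{thm:main}
For $\CC=\CC(\g,k)$ and every tuple $X$ of objects of $\CC$, the local system $V_\CC(X)$ on $\MM_n$ is geometric.
\end{theorem}
\begin{proof}
Since $\Theta\neq0$, it is a direct summand of $(V_\CC(X)\otimes\Theta)\otimes\Theta^*$. The first factor is geometric by Proposition \ref{prop:factor}, and the second by Proposition \ref{prop:theta}.
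\end{proof}

\section{Some consequences and an example}\label{sec:examples}

\begin{corollary}\label{cor:integral}
For every $\g$, $k$, $g\geq1$ and $X$, the local system $V_\CC(X)$ and all its Galois conjugates are direct sums of irreducible local systems of geometric origin. In a suitable basis, $\Gamma_n$ acts on $V_\CC(X)$ by matrices of algebraic integers.
\end{corollary}
\begin{proof}
The category $\CC$ is unitary \cite{Wenzl}, so $V_\CC(X)$ is semisimple. Each irreducible summand occurs in some $R^if_*\C$ on a dense open $U$, and $\pi_1(U)\to\Gamma_n$ is onto. The local system $R^if_*\C$ is semisimple and is the complexification of $R^if_*\Z$. So its irreducible summands are defined over number fields, they preserve lattices over the rings of integers, and their Galois conjugates are again summands. The lattices become free after a finite extension.
\end{proof}

\begin{example}
Let $\g=\mathfrak{sl}_2$, so that $\ell=k+2$ and we can take $N=4\ell$. The Borel algebra is generated by $E$ and $K$ with
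\[
K^{4\ell}=1,\qquad E^\ell=0,\qquad KE=vEK,\qquad\Delta(E)=E\otimes1+K^2\otimes E .
\]
The pair of Proposition \ref{prop:pair} is $\kappa=K^{\ell-1}$ and $\beta(K)=v^{(\ell+1)/2}$. Here $\beta(\kappa)=v^{(\ell^2-1)/2}\neq1$, so the structure is twisted quasi-pivotal but does not satisfy the twist relation of \cite{HSS}.

For odd $k$, the category $\CC(\mathfrak{sl}_2,k)$ is the Deligne product of its $SO(3)$ part with a pointed category. The representations of the pointed factor have finite image. So the $SO(3)$ representations are geometric as well, for all odd $k$. For $k=3$ these are the Fibonacci representations.
\end{example}

\end{document}
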